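\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ramp}{ramp}
\DeclareMathOperator{\clip}{clip}

\title{Bisecting many classes of points:\\ a lower bound for ham-sandwich cuts in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the following question: given $n$ points in $\R^d$ in $d$ color classes, how fast can one find a hyperplane that bisects every class?
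Lo, Matou\v{s}ek, and Steiger showed in 1994 that linear time suffices in the plane and $O(n^{d-1})$ time in general.
It has remained open whether the exponent has to grow with $d$.
We prove that it does, unless random systems of $m$ quadratic equations in $3m$ unknowns over $\F_2$ can be solved in subexponential time.
Under this assumption from multivariate cryptography, finding a ham-sandwich cut takes $n^{\Omega(d/\log d)}$ time, which is optimal up to the logarithm in the exponent.
In particular, there is no linear-time algorithm in any large fixed dimension, and the problem is not fixed-parameter tractable in $d$.
The proof gives a general framework that turns parity arguments into ham-sandwich instances of low dimension.
\end{abstract}

\section{Introduction}

By the ham-sandwich theorem, any $d$ finite point sets in $\R^d$ are bisected by a single hyperplane.
The theorem does not say where this hyperplane is, and its many relatives share this defect.
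One way to locate a bisector is to follow a half-turn.
For instance, Pilz and Schnider~\cite{PS} bisect three classes of lines in $\R^3$ by rotating a plane through $180^\circ$.
They show that a sign invariant has to change on the way, and they find the change in $O(n^2\log^2 n)$ time.
The known algorithms for such problems become polynomially slower as classes and dimensions are added.
We ask whether this is unavoidable already for the ham-sandwich theorem itself.

\begin{problem}\label{prob}
Is there a constant $a$ such that, for every fixed $d$, a ham-sandwich cut of $n$ points in $\R^d$ can be found in $O(n^a)$ time? Can one take $a=1$?
\end{problem}

A cut always exists and can be checked in linear time.
Hence a reduction from a hard decision problem would provide short certificates for both of its answers (cf.~\cite{MP}), and the usual hardness proofs do not apply.
We start instead from another problem that always has a solution.
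In \textsc{Chevalley}$_\Delta$ we are given $m$ polynomials over $\F_2$ of degree at most $\Delta$, without constant terms, in $N>\Delta m$ variables.
The task is to find a nonzero common zero, which exists by Chevalley's theorem.
Our main result is the following unconditional reduction.

\begin{theorem}\label{thm:main}
For every $\Delta$ there is a constant $C$ such that the following holds for every fixed $d\ge C$.
From an instance of \textsc{Chevalley}$_\Delta$ with $N$ variables one can construct, in deterministic time $O(2^{CN\log d/d})$, $d$ classes of points in $\R^d$ such that every ham-sandwich cut yields a solution within the same time bound.
\end{theorem}

\begin{hypothesis}\label{hyp}
There are $\Delta$ and $c>0$ such that no randomized algorithm solves \textsc{Chevalley}$_\Delta$ in time $O(2^{cN})$.
\end{hypothesis}

We check below that this worst-case hypothesis follows from the exponential hardness of random underdetermined quadratic systems.
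By Theorem~\ref{thm:main}, an $O(n^a)$ algorithm in $\R^d$ with $a\ge1$ solves \textsc{Chevalley}$_\Delta$ in time $2^{O(aN\log d/d)}$.
This gives a negative answer to Problem~\ref{prob}.

\begin{corollary}\label{cor:main}
Under Hypothesis~\ref{hyp} there is $c'>0$ such that, for every sufficiently large fixed $d$, no algorithm finds a ham-sandwich cut of $n$ points in $\R^d$ in time $O(n^{c'd/\log d})$.
In particular, there is no algorithm with running time $f(d)\,n^{o(d/\log d)}$, for any function $f$.
\end{corollary}

To our knowledge, no superlinear lower bound on the time needed to find a cut was known in any fixed dimension, even conditionally.

The same method gives a second, independent piece of evidence.
In \textsc{End-of-Line} we are given Boolean circuits $S,P\colon\{0,1\}^\ell\to\{0,1\}^\ell$ with $P(0)=0\neq S(0)$.
We must find $u$ with $P(S(u))\ne u$ or $S(P(u))\neq u\neq0$.
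The size $N$ of an instance is the total number of inputs and binary gates.

\begin{theorem}\label{thm:eol}
There is a constant $C$ such that, for all $d\geq C$, \textsc{End-of-Line} reduces in time $(dN)^C2^{CN/d}$ to finding a ham-sandwich cut in $\R^d$.
\end{theorem}

Babichenko, Papadimitriou, and Rubinstein~\cite{BPR} conjectured that \textsc{End-of-Line} needs time $2^{N/\operatorname{polylog}N}$.
Taking for $d$ a large power of $\log N$, their conjecture excludes ham-sandwich algorithms with running time $2^{d^{O(1)}}n^{d^{1-\eps}}$, for every $\eps>0$.

\subparagraph*{Preliminaries.}
A \emph{class} is a finite multiset of points.
A hyperplane \emph{bisects} it if each open side contains at most half of its points.
We let $\sgn(0)$ stand for any value in $[-1,1]$, chosen separately at each occurrence.
Then the hyperplane through the origin with normal $X$ bisects a class $P$ if and only if these values can be chosen so that $\sum_{u\in P}\sgn\langle u,X\rangle=0$.
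Our points have integer coordinates bounded by the construction time.
Coinciding points are only a convenience: by the usual perturbation argument~\cite{Ede}, a cut of a sufficiently small generic perturbation gives a cut of the original classes.

Suppose that, for some $c>0$, a uniformly random system $f(x)=0$ of $m$ quadratic equations in $3m$ unknowns over $\F_2$ cannot be solved with constant probability in time $O(2^{cm})$.
Then Hypothesis~\ref{hyp} holds with $\Delta=2$.
Indeed, take a random linear map $l$ and put
\[
g(x,x_0)=f(x)+(1+x_0)(f(0)+l(x)).
\]
The map $(f,l)\mapsto g$ is injective, so by counting coefficients $g$ is a uniformly random quadratic system with $g(0)=0$.
For a random invertible matrix $A$, the system $g\circ A$ is independent of $A$.
If an algorithm returns a nonzero zero $y$ of $g\circ A$, then $Ay=(x,x_0)$ is a uniformly random nonzero vector.
With probability more than $1/2$ we have $x_0=1$, and then $f(x)=0$.

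\subparagraph*{Related work.}
Lo, Matou\v{s}ek, and Steiger~\cite{LMS} find a cut in linear time in the plane.
In $\R^d$ their running time is proportional to that of constructing a level in an arrangement in $\R^{d-1}$, and is at most $O(n^{d-1})$.
Better $k$-set bounds, such as~\cite{Dey,OAI}, lower the exponent, but it remains $d-O(1)$.
For bisections in cross-sections, see~\cite{Sch,PS}.

Two hardness results are closest to ours.
Knauer, Tiwary, and Werner~\cite{KTW} proved W[1]-hardness in $d$ for \emph{decision} versions, in which the cut must satisfy an additional condition and may fail to exist.
This does not apply to finding a cut.
Filos-Ratsikas and Goldberg~\cite{FG}, building on~\cite{ABB}, proved that finding a cut is PPA-complete when $d$ is part of the input.
Their dimension is polynomial in the input size, so their theorem is compatible with running time $2^{O(d)}n$.

Underdetermined quadratic systems underlie the Oil and Vinegar signature schemes~\cite{KPG}.
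They can be solved in polynomial time with about $m^2$ unknowns~\cite{KPG}, but with $O(m)$ unknowns all algorithms known to us take exponential time; see~\cite{TW,LPTWY}.
The 3SUM hypothesis was recently refuted~\cite{AV}, and a $2^{o(n)}$ algorithm for 3-SAT has been announced (see the references in~\cite{CIMY}).
The latter would solve \textsc{End-of-Line} in time $2^{o(N)}$.
This is why we rest the fixed-dimensional bound on dense polynomial systems, for which no encoding by formulas of linear size is known.

We use several known ideas.
Paths were embedded into continuous maps by Hirsch, Papadimitriou, and Vavasis~\cite{HPV}, and the role of non-orientability for PPA is central in~\cite{FG}.
The pairing of assignments with monomials in Section~\ref{sec:apply} refines Papadimitriou's proof~\cite{Pap} that \textsc{Chevalley} is in PPA.
Tabulating blocks of variables is standard, see~\cite{PW}.
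Computation transcripts are used as in Rubinstein~\cite{Rub}, and Lemma~\ref{lem:signs} is in the spirit of Barron~\cite{Bar}.

\section{Cuts and Half-Turns}\label{sec:turns}

In this section we show that a ham-sandwich cut can locate the sign change in a rather general half-turn.
The dimension depends only on the number of real values that are computed, and all remaining complexity goes into the number of points.

A function is \emph{$L$-tame} if it is bounded by $L$ in absolute value, is $L$-Lipschitz, and can be evaluated to within $\delta$ in time polynomial in $L/\delta$.
We always assume $L\geq2$.
Exponents written as $O(1)$ in this section depend only on the constants $q$ and $r$, never on $d$.

\subsection{Dual interpretation of a class}

Dually, a class is a sum of sign functions of the normal vector.
Such sums approximate every odd function of a few variables.

\begin{lemma}\label{lem:signs}
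Fix $q\geq2$. Given an odd $L$-tame function $f\colon S^{q-1}\to\R$ and $\eps\in(0,1)$, one can compute in time $(L/\eps)^{O(1)}$ a multiset $P$ of integer vectors and a power of two $Q$, with $|P|,Q\le(L/\eps)^{O(1)}$, such that
\[
\Big|\frac1Q\sum_{u\in P}\sgn\langle u,X\rangle-f(X)\Big|\le\eps
\]
for all $X\in S^{q-1}$ and all choices of the values $\sgn(0)$.
\end{lemma}

\begin{proof}
Let $\rho(s)=6s(s-1)(2-s)$ on $[1,2]$ and $\rho(s)=0$ elsewhere, so that $\int\rho(s)\,ds/s=1$.
The function $Y\mapsto\rho(|Y|)f(Y/|Y|)$ on $\R^q$ is odd and $O(L)$-Lipschitz.
Let $F$ be its convolution with the kernel $\prod_j\delta^{-1}\max(0,1-|Y_j|/\delta)$, for a small $\delta>0$.
Then $F$ is odd and supported in $1/2\le|Y|\le5/2$, and for unit vectors $X$,
\[
\int_0^\infty F(sX)\,\frac{ds}{s}=f(X)\pm O(L\delta).
\]
Put $a(\xi)=(2\pi)^{-q}\int F(Y)\sin\langle\xi,Y\rangle\,dY$.
This function is $O(L)$-Lipschitz.
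The Fourier transform of the kernel gives $|a(\xi)|\le O(L)\prod_j\min(1,(\delta\xi_j)^{-2})$.
So $a$ is integrable, and Fourier inversion gives $F(Y)=\int a(\xi)\sin\langle\xi,Y\rangle\,d\xi$.
The integrals $\int_{s_0}^{s_1}\sin(sy)\,ds/s$ are uniformly bounded and tend to $\frac\pi2\sgn y$ for $y\ne0$, as $s_0\to0$ and $s_1\to\infty$.
By dominated convergence,
\[
\int_0^\infty F(sX)\,\frac{ds}{s}=\frac\pi2\int a(\xi)\sgn\langle\xi,X\rangle\,d\xi .
\]

Restricting the last integral to $[-\Lambda,\Lambda]^q$ costs $O(L\delta^{-q-1}/\Lambda)$.
Divide this cube into cells of side $\nu$, with the origin as a grid vertex, and replace the integrand on each cell by its value at the center.
The variation of $a$ costs $O(L\nu\Lambda^q)$.
The cells that meet $X^\perp$ have total volume $O(\nu\Lambda^{q-1})$, so they cost $O(L\nu\Lambda^{q-1})$, whatever signs they receive.
Choose $1/\delta$, $\Lambda$ and $1/\nu$, in this order, as integers of size $(L/\eps)^{O(1)}$ that make the total error at most $\eps/2$.

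It remains to compute the coefficient of each center by numerical integration and round it to a multiple $j/Q$ of $1/Q$.
For a suitable $Q=(L/\eps)^{O(1)}$ this costs another $\eps/2$ in total.
We put $|j|$ copies of the center into $P$, negated if $j<0$, and scale all vectors by $2/\nu$.
\end{proof}

We call $(P,Q)$ an \emph{approximant} and $|P|/Q$ its \emph{weight}.
Doubling $Q$ and all multiplicities changes neither the weight nor the function represented.
Hence approximants can be added.

Let $B=\prod_{j=1}^p[-R_j,R_j]$ be a box with $1\le R_j\le L$.
Let $V=(V_0,\dots,V_p)$ be a map from $S^1\times B$ or $[0,1]\times B$ to $\R^{p+1}$.
A point with box coordinates $x$ is an \emph{$\eta$-equilibrium} if $|V_0|\le\eta$ there and, for all $j\geq1$,
\[
V_j\le\eta\ \text{ unless } x_j=-R_j,\qquad V_j\ge-\eta\ \text{ unless } x_j=R_j .
\]

\begin{lemma}\label{lem:flat}
Fix $r$. Let $V\colon S^1\times B\to\R^{p+1}$ satisfy $V(-t,-x)=-V(t,x)$.
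Suppose that each component is given as a sum of at most $L$ $L$-tame functions, each depending on $t$ and at most $r$ coordinates of $x$.
For every $d\ge p+2$ and $\eta\in(0,1)$ one can compute in time $(dL/\eta)^{O(1)}$ $d$ classes in $\R^d$ such that every ham-sandwich cut determines an $\eta$-equilibrium.
\end{lemma}

\begin{proof}
After rescaling and replacing $L$ by $L^2$, we may assume $B=[-1,1]^p$.
Replacing each summand by its odd part, we may assume that all summands are odd.
One class is $\{0\}$, so every cut passes through the origin.
For each $j>p+2$, one class consists of the $j$-th unit vector.
So the normal of a cut is a nonzero vector $X=(t,x)\in\R^2\times\R^p$.
It remains to define classes $P_0,\dots,P_p$.

For $t\ne0$, let $\bar X\in S^1\times B$ arise from $X/|t|$ by moving each box coordinate to the nearest point of $[-1,1]$.
Let $\ramp(\xi)$ be $0$ for $|\xi|\le1$, equal to $\sgn\xi$ for $|\xi|\ge2$, and linear in between.
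A summand $\varphi$ that depends on $t$ and on the coordinates $x_I$ defines the function
\[
\varphi(\bar X)\,\Big(1-\ramp\frac{\|x_I\|_\infty}{2|t|}\Big)
\]
of $(t,x_I)$, which we set to $0$ for $t=0$.
It is odd and invariant under positive scaling.
It is $O(L)$-tame on the unit sphere, because $|t|$ is bounded below on its support.
We approximate it to within $\eta/(2L)$ by Lemma~\ref{lem:signs}, with vectors that vanish in all other coordinates.
Let $P_j$ be the sum of the approximants for the summands of $V_j$.

Let $Z$ exceed the weight of every $P_j$ by at least one.
For $j\ge1$, add to $P_j$ an approximant, with error $\eta/2$, of $Z\ramp(x_j/|t|)$.
This function of $(t,x_j)$, with value $Z\sgn x_j$ at $t=0$, is odd and $O(Z)$-tame on $S^2$.

Consider a cut with normal $X$.
If $x_j\neq0$ and $|x_j|\ge2|t|$ for some $j$, then the last approximant outweighs the rest of $P_j$, and $P_j$ is not bisected.
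Hence $t\ne0$ and $|x_j|<2|t|$ for all $j$.
Since all classes are bisected,
\[
|V_0(\bar X)|\le\eta\qquad\text{and}\qquad|V_j(\bar X)+Z\ramp(x_j/|t|)|\le\eta\quad(j\ge1).
\]
The ramp is negative only if the $j$-th box coordinate of $\bar X$ is $-1$, and positive only if it is $1$.
So $\bar X$ is an $\eta$-equilibrium.
\end{proof}

\subsection{Half-turns computed by networks}

A \emph{half-turn} is a continuous map $V\colon[0,1]\times B\to\R^{p+1}$ with
\[
V(1,-x)=-V(0,x)\quad\text{for all }x\in B.
\]
A \emph{network} of order $r$, size $s$ and bound $L$ is a sequence of $s$ real-valued nodes, each of which is an input or a gate.
A gate is a sum of at most $L$ $L$-tame functions, each of at most $r$ earlier nodes.
No chain of dependencies contains more than $r$ gates, and the outputs are gates.
Note that a single gate may depend on all earlier nodes.
On bounded domains, a network can multiply nodes or take their maximum, since these functions can be truncated outside the relevant range.

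\begin{lemma}\label{lem:turn}
For every $r$ there is $C$ such that the following holds.
Given a half-turn computed by a network of order $r$, size $s$ and bound $L$, and given $d\ge Cs$, one can compute in time $(dL)^C$ $d$ classes in $\R^d$ such that every ham-sandwich cut determines a $\frac18$-equilibrium.
\end{lemma}

\begin{proof}
We first close the half-turn up.
Let $\clip(\xi)$ be the point of $[0,1]$ nearest to $\xi$.
For $t\in S^1$ put $\theta(t)=\clip(\frac12-t_1)$ and $\lambda(t)=\clip(\frac12+t_2)$, so that $\lambda(t)+\lambda(-t)=1$.
The map
\[
V^\circ(t,x)=\lambda(t)\,V(\theta(t),x)-\lambda(-t)\,V(\theta(-t),-x)
\]
is odd.
If $|t_1|<\frac12$, then $\lambda(t)\in\{0,1\}$.
Otherwise $V(\theta(t),x)=-V(\theta(-t),-x)$.
In both cases an equilibrium $(t,x)$ of $V^\circ$ gives an equilibrium $(\theta(t),x)$ or $(\theta(-t),-x)$ of $V$.
The map $V^\circ$ is computed by a network of order $O(1)$, size $O(s)$ and bound $L^{O(1)}$, and we write $L$ again for this bound.

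We now turn the gates into coordinates.
A gate need not be an odd function, so we spend three coordinates $y^g_0,y^g_1,y^g_2\in[-L^2-1,L^2+1]$ on each gate $g$.
For $X=(t,x,y)$ put
\[
\hat g(X)=y^g_0+t_1y^g_1+t_2y^g_2 .
\]
Let $\Gamma_g(X)$ be the sum defining $g$, with each earlier gate $g'$ replaced by $\hat g'(X)$.
Let $o_g$ and $e_g$ be the odd and the even part of $\Gamma_g$.
Define a map $V^*$ whose components for the three new coordinates are
\[
y^g_0-o_g(X),\qquad y^g_1-t_1e_g(X),\qquad y^g_2-t_2e_g(X).
\]
For $0\le j\le p$, its $j$-th component is $y_0^g$, where $g$ is the output gate for $V^\circ_j$.
The map $V^*$ is odd.
Each of its summands depends on $O(1)$ coordinates and is $L^{O(1)}$-tame, so Lemma~\ref{lem:flat} applies.

Let $X$ be an $\eta$-equilibrium of $V^*$, with $\eta<1$.
As $|o_g|,|e_g|\le L^2$, no coordinate of $y$ is at the boundary, and all new components are at most $\eta$ in absolute value.
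Since $t_1^2+t_2^2=1$, we get $|\hat g(X)-\Gamma_g(X)|\le3\eta$.
By induction on the depth, which is constant, $|\hat g(X)-g(t,x)|\le\eta L^{O(1)}$ for all gates.
The same holds at $-X$, which is also an $\eta$-equilibrium.
For the output gate $g$ of $V_j^\circ$, which is an odd function, it follows that $y_0^g=\frac12(\hat g(X)-\hat g(-X))$ is within $\eta L^{O(1)}$ of $V_j^\circ(t,x)$.
For a suitable $\eta=L^{-O(1)}$, the point $(t,x)$ is therefore a $\frac18$-equilibrium of $V^\circ$.
\end{proof}

\section{The Reduction}

We now construct half-turns in which the sign change is hidden at the solution of a given parity argument.
From here on, an \emph{equilibrium} is a $\frac18$-equilibrium.

\subsection{A general framework}

A \emph{table circuit} of order $r$, size $s$ and bound $M$ is defined like a network, but its nodes are integers and each gate is a sum of at most $M$ \emph{look-ups}.
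A look-up is a function of at most $r$ earlier nodes with values in $\{-M,\dots,M\}$.
It is given by a table, and it vanishes if some argument exceeds $M$ in absolute value.
The framework takes the following input:
\begin{enumerate}
\item a set $W=\prod_{j=1}^K\{1,\dots,M_j\}$ of even cardinality, with all $M_j\le M$;
\item an involution $\gamma$ of $W$, computed by a table circuit of order $r$, size $s$ and bound $M$;
\item a fixed point $u_0$ of $\gamma$.
\end{enumerate}
By parity, $\gamma$ has another fixed point.

\begin{theorem}\label{thm:framework}
For every $r$ there is $C$ such that, for every input as above and every $d\ge Cs$, one can compute in time $(dM)^C$ $d$ classes in $\R^d$ such that every ham-sandwich cut yields a fixed point of $\gamma$ other than $u_0$.
\end{theorem}

The idea is to color the points of a symmetric grid with two signs, so that the two points of each orbit of $\gamma$ get opposite signs.
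During the half-turn we transport this coloring along $\gamma$.
It arrives as its own negative, except at the fixed points, and so equilibria can occur only there.

\paragraph{Four sets of lattice points.}
We may assume $M\ge\max(s,2)$.
Identify $\{1,\dots,M_j\}$ with $\{\pm2,\dots,\pm M_j\}$ if $M_j$ is even, and with $\{0,\pm2,\dots,\pm(M_j-1)\}$ otherwise.
Then $W=-W$ and $0\notin W$.
Put $W_0=W\cup\{0\}$.
Let $\beta$ be the involution of $W_0$ that exchanges $0$ and $u_0$ and agrees with $\gamma$ elsewhere.
We need a fixed point of $\beta$.

We work in $\Z^{2K}$, and call the two halves of a vector its \emph{registers}.
With $<$ denoting the lexicographic order and $u$ ranging over $W_0$, define $D=\{(u,u)\}$ and
\begin{align*}
U_0&=\{(u,u):u<\beta u\}, & U_1&=\{(u,-\beta u):u<\beta u\},\\
U_2&=\{(-u,-u):u>\beta u\}, & U_3&=\{(-u,-u):u\ge\beta u\}.
\end{align*}
Then $U_3=D\setminus(-U_0)$, and the points of $U_3\setminus U_2$ correspond to the fixed points of $\beta$.
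Let $J$ be the set of lattice points outside $D$ whose first nonzero coordinate is positive.
For $z\notin D$, exactly one of $z$ and $-z$ is in $J$.
Hence, for all $z\in\Z^{2K}$,
\begin{equation}\label{eq:anti}
-z\in J\cup U_3\iff z\notin J\cup U_0 .
\end{equation}

A \emph{shear} is a bijection $z\mapsto z+\delta(z)$ of $\Z^{2K}$, where $\delta$ depends only on one register, changes only the other one, and has even entries of absolute value at most $2M$.
Consider the shears
\[
(u,v)\mapsto(u,\,v-u-\beta u)\qquad\text{and}\qquad(u,v)\mapsto(u+v-\beta(-v),\,v),
\]
where the first is the identity for $u\notin W_0$ and the second for $v\notin W_0$.
The first maps $U_0$ onto $U_1$, and the second maps $U_1$ onto $U_2$.

On $[-7M,7M]^{2K}$, these shears and the indicator functions $\chi_J$ and $\chi_{U_i}$ are computed by table circuits of order $O(1)$, size $O(s)$ and bound $M^{O(1)}$.
For a lexicographic comparison of $u$ and $v$, we use one gate for each $i$ to count the indices $j<i$ with $u_j\neq v_j$.
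One more gate sums the comparisons of $u_i$ and $v_i$ over those $i$ for which this count is zero.

\paragraph{Real arguments.}
Let $\omega$ be the odd triangle wave with $\omega(\xi)=\xi$ for $|\xi|\le\frac12$ and $\omega(\xi+1)=-\omega(\xi)$.
It has period $2$, and $|\omega(\xi)|$ is the distance from $\xi$ to $\Z$.
We apply it to vectors coordinatewise.
For a function $f$ on a lattice, define
\[
\tilde f(x)=f(\lfloor x\rceil)\cdot\max\Big\{0,\ 1-\sum_i\max(0,\,8|\omega(x_i)|-1)\Big\},
\]
where $\lfloor x\rceil$ is a nearest lattice point.
We say that $x$ is \emph{near} a lattice point $z$ if $\|x-z\|_\infty\le\frac18$.
In that case $\tilde f(x)=f(z)$.

If $f$ is computed by a table circuit, then $\tilde f$ is computed by a network with comparable parameters.
Indeed, extend each look-up to a tame function that is constant within $\ell_\infty$-distance $\frac14$ of each lattice point.
The resulting network outputs $f(\lfloor x\rceil)$ whenever the second factor above is nonzero, and we multiply it by that factor.

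\paragraph{Frames.}
Our box has coordinates $h\in[-1,1]$ and $x\in[-4M,4M]^{2K}$.
We write the components of the half-turn as $(G,H,E)$, where $G=V_0$, $H$ belongs to $h$, and the vector $E$ belongs to $x$.
At an equilibrium we have the following.
\begin{enumerate}
\item[(a)] If $E_i=\omega(x_i)$, then $x_i$ is within $\frac18$ of an integer. (The endpoints $\pm4M$ are integers.)
\item[(b)] If $H>\frac18$ then $h=-1$, and if $H<-\frac18$ then $h=1$.
\end{enumerate}
Let $\kappa(\xi)=\max(0,1-2|\xi|)$.
For a set $U$ of lattice points, let $c_U$ be the extension $\tilde f$ of $f=1-2\chi_{J\cup U}$.
Let $w$ be the extension of $2\chi_J-1$, and put
\[
g_U(h,x)=1-2\kappa(h+1)\tilde\chi_J(x)-2\kappa(h-1)\tilde\chi_U(x).
\]
We define four \emph{frames}, that is, values of the half-turn at a fixed time:
\begin{align*}
\mathsf A_U&=(c_U,\ h,\ \omega(x)), & \mathsf B_U&=(c_U,\ w,\ \omega(x)),\\
\mathsf C_U&=(g_U,\ w,\ \omega(x)), & \mathsf O_U&=(g_U,\ -h,\ \omega(x)).
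\end{align*}
When $H=-h$, an equilibrium must lie on one of three \emph{sheets}: $h=-1$, $|h|\le\frac18$, or $h=1$.
The frame $\mathsf O_U$ keeps $J$ on the first sheet and $U$ on the last one.
This will allow us to move $U$ without moving $J$.

\begin{lemma}\label{lem:open}
For $U\subseteq D$, the linear homotopies $\mathsf A_U\to\mathsf B_U\to\mathsf C_U\to\mathsf O_U$ have no equilibrium.
\end{lemma}

\begin{proof}
At an equilibrium, $x$ is near a lattice point $z$ by (a).
We show that $G=\pm1$, which is a contradiction.
In the first homotopy, $G=c_U(z)=\pm1$.

In the second, if $z\in J$, then $H=1$ and so $h=-1$; thus $c_U=g_U=-1$.
If $z\notin J$, then $H=-1$ and so $h=1$; thus $c_U=g_U=1-2\chi_U(z)$.

In the third, $G=g_U$ and $H=(1-\lambda)w-\lambda h$ for some $\lambda\in[0,1]$.
Suppose $z\in J$, so that $z\notin U$.
Then $H\ge\frac12$ for $h\le-\frac12$.
By (b), either $h=-1$ and $G=-1$, or $h>-\frac12$ and $G=1$.
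Suppose $z\notin J$.
Then $H\le-\frac12$ for $h\ge\frac12$.
So either $h=1$ and $G=\pm1$, or $h<\frac12$ and $G=1$.
\end{proof}

\begin{lemma}\label{lem:shear}
Let $U\subseteq[-M,M]^{2K}$ and let $\sigma(z)=z+\delta(z)$ be a shear.
Let $\tilde\delta$ be the extension of $\delta$, regarded as a function of its one controlling register, and put
\[
y_\lambda=x-\lambda\,\kappa(h-1)\,\tilde\delta(x),\qquad
\mathsf S_\lambda=(g_U(h,y_\lambda),\ -h,\ \omega(y_\lambda)).
\]
Then neither the homotopy $(\mathsf S_\lambda)_{\lambda\in[0,1]}$, which starts at $\mathsf O_U$, nor the linear homotopy $\mathsf S_1\to\mathsf O_{\sigma U}$ has an equilibrium.
\end{lemma}

\begin{proof}
Consider an equilibrium.
As $H=-h$ throughout, it lies on one of the three sheets.
On the first two sheets we have $y_\lambda=x$, the point $x$ is near a lattice point $z$, and $G=1-2\kappa(h+1)\chi_J(z)=\pm1$.
So $h=1$.
The controlling register is not moved, so by (a) it is near a lattice point.
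Hence $\tilde\delta(x)$ is a value of $\delta$, and its entries are even integers.

In the first homotopy, $G=1-2\tilde\chi_U(y_\lambda)$.
If a coordinate of the moving register of $x$ equals $\pm4M$, then the corresponding coordinate of $y_\lambda$ is at least $2M\ge M+2$ in absolute value, and $G=1$.
Otherwise $|\omega|\le\frac18$ on all coordinates of $y_\lambda$.
Then $y_\lambda$ is near a lattice point, and $G=\pm1$.

In the second homotopy, $\omega(y_1)=\omega(x)$ by periodicity.
So $x$ is near a lattice point $z$, and $y_1$ is near $\sigma^{-1}z$.
Both ends of the homotopy have $G=1-2\chi_{\sigma U}(z)=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:framework}]
Concatenate the homotopies
\[
\mathsf A_{U_0}\to\mathsf O_{U_0}\to\mathsf O_{U_1}\to\mathsf O_{U_2}\to\mathsf O_{U_3}\to\mathsf A_{U_3}.
\]
The first and the last arrow come from Lemma~\ref{lem:open}, the second and third come from Lemma~\ref{lem:shear}, and the fourth is linear.
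By \eqref{eq:anti}, and since $\omega$ is odd, $\mathsf A_{U_3}(-h,-x)=-\mathsf A_{U_0}(h,x)$ everywhere on the box.
So we have a half-turn.

It consists of eleven stages $V^i_\lambda$, $\lambda\in[0,1]$.
Each is computed by a network of order $O(1)$, size $O(s)$ and bound $M^{O(1)}$.
The same is true of their concatenation, whose value at time $\theta$ is
\[
V^1_0+\sum_{i=1}^{11}\big(V^i_{\clip(11\theta-i+1)}-V^i_0\big).
\]
Thus Lemma~\ref{lem:turn} applies, and every cut determines an equilibrium.

By Lemmas~\ref{lem:open} and~\ref{lem:shear}, the equilibrium belongs to the stage $\mathsf O_{U_2}\to\mathsf O_{U_3}$.
There $x$ is near a lattice point $z$, and $G=\pm1$ unless $h=1$ and $z\in U_3\setminus U_2$.
So $z=(-u,-u)$ for a fixed point $u$ of $\beta$.
Up to sign, $z$ is obtained by scaling and rounding $2K$ coordinates of the normal of the cut.
\end{proof}

\subsection{Applying the framework}\label{sec:apply}

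Papadimitriou's parity argument~\cite{Pap} for Chevalley's theorem expands $\prod_i(1+f_i)$ by choosing one monomial for each equation.
Such a choice takes $\Theta(N\log N)$ bits, which is too much for a fixed dimension.
We expand in two steps instead.
This needs only $O(N\log k)$ bits, split into $O(k)$ numbers, and the pairing can be computed by a table circuit.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f_1,\dots,f_m$ be the polynomials.
Fix $k\ge\max(\Delta,2)$ and put $q=\lceil N/k\rceil$.
We may assume $N\ge k^{\Delta+1}$, as smaller instances have constant size.
Split the variables into $k$ nonempty \emph{blocks} and the equations into $k$ \emph{groups}, each of size at most $q$.
Let $\E$ be the family of all sets of $\Delta$ blocks, in some fixed order, so that $|\E|\le k^\Delta$.
We reduce all polynomials by $x_j^2=x_j$ and write
\[
1+f_i=\sum_{e\in\E}g_{i,e},
\]
where $g_{i,e}$ has degree at most $\Delta$ and uses only the blocks in $e$.

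\emph{Terms.}
For a group $I$ and a map $\alpha\colon I\to\E$, let $G_{\alpha,e}=\prod_{i:\,\alpha(i)=e}g_{i,e}$.
A \emph{term} of $I$ is a tuple $\tau=(\alpha,(\mu_e)_{e\in\E})$ in which each $\mu_e$ is a monomial occurring in $G_{\alpha,e}$.
It is \emph{true} at $x$ if $\mu_e(x)=1$ for all $e$.
The degrees of the $\mu_e$ add up to at most $\Delta|I|$.
So, for fixed $\alpha$, the monomials are specified by at most $\Delta q$ elements of a set of size $|\E|\Delta q$.
The number of terms of $I$ is therefore at most
\[
|\E|^q\,(3|\E|)^{\Delta q}=2^{O(q\log k)} .
\]

\emph{Pairing the true terms of a group.}
In an ordered list we pair the first entry with the second, the third with the fourth, and so on.
One entry is unpaired if the length is odd, and none otherwise.
Fix $x$.
We pair in this way the monomials of each $G_{\alpha,e}$ that equal $1$ at $x$; one of them is unpaired exactly if $G_{\alpha,e}(x)=1$.
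For each $i$ we also pair the sets $e$ with $g_{i,e}(x)=1$; one of them is unpaired exactly if $f_i(x)=0$.
For a term $\tau$ of $I$ that is true at $x$, define $\iota(\tau)$ as follows.
\begin{enumerate}
\item If some $\mu_e$ has a partner, take the first such $e$ and replace $\mu_e$ by its partner.
\item Otherwise $g_{i,\alpha(i)}(x)=1$ for all $i\in I$. If some $\alpha(i)$ has a partner in the list of $i$, take the first such $i$ and replace $\alpha(i)$ by its partner. For the resulting map $\alpha'$, all $G_{\alpha',e}(x)$ equal $1$, and we replace each $\mu_e$ by the unpaired monomial of $G_{\alpha',e}$.
\item Otherwise $\iota(\tau)=\tau$.
\end{enumerate}
In the first two cases, the new term is true at $x$ and falls under the same case with the same $e$ or $i$.
So $\iota$ is an involution.
It has exactly one fixed point if $f_i(x)=0$ for all $i\in I$, and none otherwise.

\emph{The involution.}
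Let $W$ consist of all tuples $(x,\tau_1,\dots,\tau_k)$, where $x\in\F_2^N$ and $\tau_j$ is a term of the $j$-th group.
We represent such a tuple by $2k$ numbers, one for each block and one for each term.
The cardinality of $W$ is even.
Together, the $k$ terms contain at most $\Delta m<N$ variables.
If some term is false at $x$, then $\gamma$ flips the first variable that occurs in none of the terms; this leaves that term false.
If all terms are true, then $\gamma$ applies $\iota$ to the first term that $\iota$ does not fix, if there is one.

Then $\gamma$ is an involution, and its fixed points correspond bijectively to the common zeros of $f_1,\dots,f_m$.
We compute directly the fixed point $u_0$ that belongs to $x=0$.

\emph{The circuit.}
Write $x_e$ for the $\Delta$ blocks in $e$.
For each group we use the following gates.
Each of (i)--(iv) and (vi) is a sum over $e\in\E$ of look-ups that read $x_e$, the term $\tau$, and previous gates of this list.
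The other two are single look-ups.
A look-up whose description does not apply returns $0$.
\begin{enumerate}
\item[(i)] The number with $|\E|$ bits that records which $\mu_e$ have a partner.
\item[(ii)] The result of case 1. Here only the summand of the first such $e$ is nonzero.
\item[(iii)] Two numbers in base $|\E|+1$, with one digit for each $i\in I$. The digits of the first count the sets $e$ with $g_{i,e}(x)=1$, and those of the second count the ones among them with $e\le\alpha(i)$. In case 2, $\alpha(i)$ is unpaired exactly if its two digits are equal and odd. So these numbers determine the index $i$ of case 2, or that there is none.
\item[(iv)] The number with bits $g_{i,e}(x)$, $e\in\E$, for this $i$.
\item[(v)] The map $\alpha'$.
\item[(vi)] The tuple of unpaired monomials for $\alpha'$, as a mixed-radix number. Its digit $e$ is the position of the monomial in $G_{\alpha',e}$, and the radices depend only on $\alpha'$.
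\item[(vii)] The term $\iota(\tau)$.
\end{enumerate}
For each block, one gate sums $k$ look-ups to obtain a number in base $k+1$ whose digits count the terms containing each variable of the block.
Three further gates count the monomials that vanish at $x$, record in $k$ bits which blocks have an unused variable, and record in $k$ bits which terms $\iota$ moves.
Each of the $2k$ outputs is then a single look-up.

This circuit has size $O(k)$, and its order depends only on $\Delta$.
Since $|\E|\le q$, it has a bound $M=2^{O(q\log k)}$ that exceeds all gate values.
Each $G_{\alpha,e}$ has at most $\Delta q$ variables, so all tables can be filled in time $M^{O(1)}$.
For a given large $d$, we choose $k=\Theta(d)$ such that Theorem~\ref{thm:framework} applies.
The construction takes time $(dM)^{O(1)}=d^{O(1)}2^{O(N\log d/d)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eol}]
A \emph{state} assigns a bit to each of the $N$ inputs and gates of $S$ and $P$.
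Let $a(u)$ list these bits for $S$ on input $u$, and let $b(u)$ do so for $P$.
We turn the state $(a(P(u)),b(u))$ into $(a(u),b(S(u)))$, one bit at a time:
\begin{enumerate}
\item erase the gates of $S$, then the inputs of $S$, then the gates of $P$;
\item copy the inputs of $P$ to the inputs of $S$, then erase the inputs of $P$;
\item compute the gates of $S$, copy its outputs to the inputs of $P$, and compute the gates of $P$.
\end{enumerate}
Gates are erased in reverse topological order and computed in topological order.
Each of the $2N$ steps adds to one bit, modulo $2$, a function of at most two other bits.
So each step is its own inverse.

Let $T_j$ be the set of states after $j$ steps, as $u$ varies.
In $T_j$, one of the two input vectors equals $u$ and is arbitrary.
Every other bit is either $0$ or a prescribed function of at most two bits, without cyclic dependencies.
So $T_j$ is defined by at most $N$ conditions on at most three bits each.
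The point of $T_0$ that belongs to $u$ lies outside $T_{2N}$ exactly if $S(P(u))\ne u$.
The point of $T_{2N}$ that belongs to $u$ lies outside $T_0$ exactly if $P(S(u))\neq u$.

Let $W=\{0,\dots,2N\}\times\{0,1\}^N\times\{+,-\}$, and let $\gamma$ exchange the following pairs:
\begin{itemize}
\item $(j,z,+)$ and $(j,z,-)$, if $z\notin T_j$;
\item $(j,z,+)$ and $(j+1,z',-)$, if $j<2N$, $z\in T_j$, and step $j+1$ turns $z$ into $z'$;
\item $(2N,z,+)$ and $(0,z,-)$, if $z\in T_0\cap T_{2N}$.
\end{itemize}
The fixed points of $\gamma$ correspond to the points in exactly one of $T_0$ and $T_{2N}$.
The point of $T_0$ for $u=0$ gives a known fixed point, and every other fixed point gives a solution.

Split the state into $k\le N$ blocks of at most $\lceil N/k\rceil$ bits.
The number of violated conditions of $T_j$, and the bit added in a step, are sums of $O(N)$ look-ups that read $j$, the sign, and at most three blocks.
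So $\gamma$ has a table circuit of constant order, size $O(k)$ and bound $O(N+2^{\lceil N/k\rceil})$.
Apply Theorem~\ref{thm:framework} with $k=\min(N,\Theta(d))$.
\end{proof}

\section{Conclusion}

We have shown that the exponent of the ham-sandwich problem in $\R^d$ lies between $\Omega(d/\log d)$ and $d-1$, unless Chevalley's theorem has subexponential algorithms in every constant degree.
The reductions are unconditional, but the lower bounds are not.
We have not optimized the constants, and our bounds say nothing about small dimensions.

The logarithmic loss arises only in the encoding of polynomial systems, since Theorem~\ref{thm:framework} is linear in the size of the circuit.
It would be interesting to remove it.
It is also natural to ask whether Corollary~\ref{cor:main} holds for points on the moment curve, that is, for necklace splitting with $d$ colors.
Finally, Lemma~\ref{lem:turn} is the only place where the framework uses ham-sandwich cuts.
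Proving it for another partition theorem, for example for bisections in cross-sections~\cite{Sch}, would transfer both lower bounds to that theorem.

\begin{thebibliography}{99}
\bibitem{ABB} J.~Aisenberg, M.~L. Bonet, and S.~Buss. 2-D Tucker is PPA complete. \emph{J. Comput. Syst. Sci.}, 108:92--103, 2020.
\bibitem{AV} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem{BPR} Y.~Babichenko, C.~Papadimitriou, and A.~Rubinstein. Can almost everybody be almost happy? In \emph{Proc. ITCS}, 2016. arXiv:1504.02411.
\bibitem{Bar} A.~R. Barron. Universal approximation bounds for superpositions of a sigmoidal function. \emph{IEEE Trans. Inform. Theory}, 39:930--945, 1993.
\bibitem{CIMY} T.~M. Chan, R.~Itakura, Z.~Ma, and Y.~Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813, 2026.
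\bibitem{Dey} T.~K. Dey. Improved bounds for planar $k$-sets and related problems. \emph{Discrete Comput. Geom.}, 19:373--382, 1998.
\bibitem{Ede} H.~Edelsbrunner. \emph{Algorithms in Combinatorial Geometry}. Springer, 1987.
\bibitem{FG} A.~Filos-Ratsikas and P.~W. Goldberg. The complexity of splitting necklaces and bisecting ham sandwiches. In \emph{Proc. STOC}, 2019. arXiv:1805.12559.
\bibitem{HPV} M.~D. Hirsch, C.~H. Papadimitriou, and S.~A. Vavasis. Exponential lower bounds for finding Brouwer fixed points. \emph{J. Complexity}, 5:379--416, 1989.
\bibitem{KPG} A.~Kipnis, J.~Patarin, and L.~Goubin. Unbalanced Oil and Vinegar signature schemes. In \emph{Proc. EUROCRYPT}, 1999.
\bibitem{KTW} C.~Knauer, H.~R. Tiwary, and D.~Werner. On the computational complexity of ham-sandwich cuts, Helly sets, and related problems. In \emph{Proc. STACS}, pages 649--660, 2011.
\bibitem{LMS} C.-Y. Lo, J.~Matou\v{s}ek, and W.~Steiger. Algorithms for ham-sandwich cuts. \emph{Discrete Comput. Geom.}, 11:433--452, 1994.
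\bibitem{LPTWY} D.~Lokshtanov, R.~Paturi, S.~Tamaki, R.~Williams, and H.~Yu. Beating brute force for systems of polynomial equations over finite fields. In \emph{Proc. SODA}, 2017.
\bibitem{MP} N.~Megiddo and C.~H. Papadimitriou. On total functions, existence theorems and computational complexity. \emph{Theoret. Comput. Sci.}, 81:317--324, 1991.
\bibitem{OAI} OpenAI. A power saving for planar halving lines. Preprint, github.com/openai/math, 2026.
\bibitem{Pap} C.~H. Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. \emph{J. Comput. Syst. Sci.}, 48:498--532, 1994.
\bibitem{PW} M.~P\u{a}tra\c{s}cu and R.~Williams. On the possibility of faster SAT algorithms. In \emph{Proc. SODA}, 2010.
\bibitem{PS} A.~Pilz and P.~Schnider. Bisecting three classes of lines. arXiv:1909.04419, 2019.
\bibitem{Rub} A.~Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. In \emph{Proc. FOCS}, 2016.
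\bibitem{Sch} P.~Schnider. Ham-sandwich cuts and center transversals in subspaces. In \emph{Proc. SoCG}, 2019. arXiv:1903.12516.
\bibitem{TW} E.~Thomae and C.~Wolf. Solving underdetermined systems of multivariate quadratic equations revisited. In \emph{Proc. PKC}, 2012.
\end{thebibliography}

\end{document}
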